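\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ECH}{\operatorname{ECH}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\oO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\lon}{\mathfrak l}
\newcommand{\mer}{\mathfrak m}

\title[The strong Weinstein conjecture]{The Strong Weinstein Conjecture for Hyperbolic and Non-Fibered $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Reeb flow on a closed $3$--manifold has a nonempty collection of closed orbits with total homology class zero, provided the manifold is hyperbolic or does not fiber over the circle. No nondegeneracy is assumed. This establishes the strong Weinstein conjecture of Abbas, Cieliebak and Hofer in dimension three, except for certain tight contact structures on surface bundles with periodic or reducible monodromy. The non-fibered case follows from Floer homology. In the hyperbolic case we use holomorphic curves to construct a global section, and then play a horseshoe in its return map against the Weyl law of embedded contact homology.
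\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Holomorphic curves in the symplectization of a contact $3$--manifold are valued above all for what they reveal about the Reeb flow. The most detailed information comes from the finite energy foliations of Hofer, Wysocki and Zehnder \cite{HWZ03}, and Wendl's compactness theorem \cite{We} was designed as a step toward transporting such foliations from one contact form to another. A principal target of this deformation strategy is a conjecture of Abbas, Cieliebak and Hofer \cite{ACH}. By deforming the holomorphic pages of a planar open book, they found closed orbits whose homology classes add up to zero. The \emph{strong Weinstein conjecture} asserts that every Reeb flow has such a collection of orbits.

Taubes's proof of the Weinstein conjecture \cite{Ta07} produces closed orbits with total class $\Gamma$ whenever $c_1(\xi)+2\PD(\Gamma)$ is torsion. This settles the strong conjecture when $c_1(\xi)$ is torsion. The general case is listed as open in Hutchings's recent survey \cite[\S1.2]{Hu26}.

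To see where the difficulty lies, suppose that the conjecture fails for some flow. Then there is a nonzero class $z\in H^1(M;\RR)$ which is nonnegative on every closed orbit, so the flow resembles a suspension. Floer homology confirms the resemblance by forcing $M$ to fiber over the circle. At that point it has nothing more to offer, since the Floer group in class zero is generated by the empty set. When $M$ is hyperbolic we continue by dynamical means, using two ingredients:
\begin{itemize}
\item \emph{A global section}, obtained from holomorphic curves together with the assumed failure of the conjecture.
\item \emph{A bound on backtracking}: orbit segments that leave a certain horseshoe and return to it cannot be very negative with respect to $z$.
\end{itemize}
The bound shows that every closed orbit created by a suitably placed perturbation has large $z$--degree. Such orbits are invisible to the spectral invariants of embedded contact homology, and this contradicts the Weyl law.

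\subsection{Setup and main results}

Throughout, $M$ is a closed connected $3$--manifold and $\lambda$ is a smooth contact form on $M$, with contact structure $\xi=\ker\lambda$, Reeb vector field $X$ and flow $\varphi^t$. We orient $M$ by $\lambda\wedge d\lambda$. Closed orbits are oriented by $X$ and may be degenerate.

\begin{defn}
A \emph{Reeb link} is a nonempty finite collection of closed orbits $\gamma_i$ with positive integer multiplicities $m_i$. It is \emph{null-homologous} if $\sum m_i[\gamma_i]=0$ in $H_1(M;\ZZ)$.
\end{defn}

\begin{thm}\label{thm:main}
If $M$ is hyperbolic, or if $M$ does not fiber over the circle, then every contact form on $M$ has a null-homologous Reeb link.
\end{thm}

Our proof also restricts the contact structure of a possible counterexample.

\begin{thm}\label{thm:exception}
Suppose $\lambda$ has no null-homologous Reeb link. Then $\xi$ is tight, and $M$ fibers over the circle with a fiber $F$ of genus $g\ge2$ such that $|\langle c_1(\xi),[F]\rangle|=2g-2$. Moreover, the monodromy is periodic or reducible.
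\end{thm}

For a link $L$ of closed orbits, let $M_L$ be the compact manifold obtained from $M$ by replacing each component of $L$ with the torus of its normal directions. The field $X$ extends smoothly to $M_L$ and is tangent to the boundary (see \cite{Hr}).

\begin{defn}
A \emph{global section} over $L$ is a connected fiber $S$ of a fibration $M_L\to S^1$ whose fibers are transverse to $X$.
\end{defn}

When a global section is available we obtain a stronger conclusion.

\begin{thm}\label{thm:span}
If $M$ is hyperbolic and the flow has a global section, then every element of $H_1(M;\RR)$ is a nonnegative linear combination of classes of closed orbits.
\end{thm}

By \cite{CDHR}, Theorem~\ref{thm:span} applies to a $C^\infty$--open and dense set of contact forms. Some topological hypothesis is necessary: the closed orbits of $\cos\theta\,dx+\sin\theta\,dy$ on $T^3$ span only a plane.

\subsection{Discussion}

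We do not prove the conjecture in full. The case left open is the one described in Theorem~\ref{thm:exception}. Our argument needs a horseshoe on which $z$ is nonzero, and we have no way to produce one when the relevant part of $M$ is Seifert fibered.

Besides the planar and torsion cases, the conjecture was known when $\xi$ is overtwisted or $\pi_2(M)\ne0$, by Hofer \cite{Ho}. Taubes \cite{Ta09} showed how nonvanishing results in Seiberg--Witten Floer homology yield Reeb links in prescribed classes. Section~\ref{sec:fiber} combines his principle with a theorem of Friedl and Vidussi \cite{FV}, much as their theorem is used to show that $M$ fibers when $S^1\times M$ is symplectic.

Several further ideas are borrowed. The use of the curves counted by the $U$--map as surfaces transverse to the flow is due to Colin, Dehornoy and Rechtman \cite{CDR}. Its combination with Schwartzman's criterion comes from \cite{CDHR}. Both papers start from nondegenerate forms, and the work in \S\ref{sec:section} consists in removing that assumption in our situation. The idea that a mesh of stable and unstable manifolds bounds the homological deviation of all orbits is due to Addas-Zanata \cite{AZ}, in his work on Boyland's conjecture for the torus; see also \cite{AZJ}. The final perturbation argument is the one by which Irie proved the $C^\infty$ closing lemma \cite{Ir}.

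\section{Embedded contact homology and holomorphic curves}\label{sec:ech}

We first collect the known results that we need, with \cite{Hu14} as a general reference. An \emph{orbit set} is a Reeb link or the empty set, and its \emph{action} is the integral of $\lambda$ over it. The set of all actions has measure zero \cite{Ir}.

For $\Gamma\in H_1(M;\ZZ)$, the group $\ECH(M,\xi,\Gamma)$, with $\ZZ/2$ coefficients, is the homology of a complex generated by certain orbit sets in class $\Gamma$ for any nondegenerate form defining $\xi$. The complex is filtered by action. Fix once and for all a class $\Gamma_0$ for which $c_1(\xi)+2\PD(\Gamma_0)$ is torsion.

\begin{enumerate}
\item[(E1)] $\ECH(M,\xi,\Gamma)$ is isomorphic to the monopole Floer cohomology of a spin$^c$ structure $\mathfrak s_\Gamma$ with $c_1(\mathfrak s_\Gamma)=c_1(\xi)+2\PD(\Gamma)$ \cite{Ta10}. In particular it is nonzero for only finitely many $\Gamma$ \cite{KM}.
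\item[(E2)] Each nonzero $\sigma\in\ECH(M,\xi,\Gamma)$ has a spectral invariant $c_\sigma(\lambda)$. For nondegenerate $\lambda$, it is the least action level at which $\sigma$ can be represented. It is monotone, homogeneous and $C^0$--continuous in $\lambda$. For every $\lambda$, it is the action of an orbit set in class $\Gamma$ \cite{CGH}.
\item[(E3)] There are nonzero classes $\sigma_k\in\ECH(M,\xi,\Gamma_0)$, $k\geq1$, with $U\sigma_{k+1}=\sigma_k$, such that
$$
\lim_{k\to\infty}\frac{c_{\sigma_k}(\lambda)^2}{k}=2\int_M\lambda\wedge d\lambda
$$
for every $\lambda$ defining $\xi$ \cite{CGH,CGHR}.
\item[(E4)] If $\lambda_+>\lambda_-$ are nondegenerate forms defining $\xi$, there is a map from the action-filtered homology of $\lambda_+$ to that of $\lambda_-$ which preserves the class $[\emptyset]$ \cite{HT}.
\end{enumerate}

\begin{lemma}\label{lem:rankone}
If $\lambda$ has no null-homologous Reeb link, then $\ECH(M,\xi,0)\cong\ZZ/2$.
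\end{lemma}

\begin{proof}
By (E2), a nonzero class $\sigma$ in this group has $c_\sigma(\lambda)=0$. By monotonicity and homogeneity, $c_\sigma$ then vanishes for every form defining $\xi$, so $\sigma=[\emptyset]$.

Suppose $[\emptyset]=0$. For a fixed nondegenerate form $\lambda_+>2\lambda$, the empty set is then a boundary below some action level $T$. By (E4) the same holds for all nondegenerate forms near $\lambda$. Each of them therefore has a null-homologous Reeb link of action at most $T$. Passing to a limit gives one for $\lambda$, a contradiction.
\end{proof}

A compatible complex structure $J$ on $\xi$ defines the usual $\RR$--invariant almost complex structure on $\RR\times M$, with $J\partial_s=X$. Write $\pi:\RR\times M\to M$ for the projection. Since $U\sigma_2\neq0$, the definition of the $U$--map and the continuity of $c_{\sigma_2}$ give the following.

\begin{enumerate}
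\item[(C1)] There is $T>0$ such that, for every nondegenerate form close to $\lambda$ that defines $\xi$, generic $J$ and generic $p\in M$, there is a connected embedded holomorphic curve through $(0,p)$ which is not a trivial cylinder and whose positive ends have total action less than $T$.
\end{enumerate}

For such a curve, Stokes' theorem bounds by $T$ both its total $d\lambda$--energy and the $\lambda$--length of each slice $\{s=\mathrm{const}\}$. Hence its area in any $[s,s+1]\times M$ is at most $2T$. Taubes's compactness theorem \cite{Ta98} now gives:

\begin{enumerate}
\item[(C2)] Let $C_n$ be $\RR$--translates of curves as in (C1), for data $(\lambda_n,J_n)$ converging smoothly to $(\lambda,J)$. Then a subsequence converges to a proper $J$--holomorphic curve with multiplicities, both as currents and locally in the Hausdorff sense. The limit satisfies the same bounds.
\end{enumerate}

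Finally, let $C$ be a curve as in (C1), and let $L_C$ be the link underlying its asymptotic orbits. Intersection with $\pi(C)$ defines a class $y_C\in H^1(M\setminus L_C;\ZZ)$. We choose the sign so that Reeb trajectories cross positively, as they do by positivity of intersections. Let $\beta$ be a simple closed orbit, let $\lon$ and $\mer$ be a longitude and meridian on a very thin tube around $\beta$, and let $\theta$ be the rotation number of $\beta$ relative to $\lon$. An end of $C$ at the $j$--fold cover of $\beta$ has a winding number $w$. This satisfies $w\le j\theta$ at positive ends and $w\ge j\theta$ at negative ends (\cite{HWZ95}; cf.\ \cite[\S3]{We}). Therefore
\begin{equation}\label{eq:winding}
y_C(\lon+\theta\mer)=C\cdot(\RR\times\beta)+\sum_{+}(j\theta-w)+\sum_{-}(w-j\theta)\ \ge\ 0,
\end{equation}
where the sums run over the positive and negative ends at covers of $\beta$.

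\section{Fibrations from Floer homology}\label{sec:fiber}

We will use the following elementary remark several times. A nontrivial relation with nonnegative real coefficients among classes of closed orbits in $H_1(M;\RR)$ can be made rational, and then integral. It therefore yields a null-homologous Reeb link.

Let $\sS=\{\Gamma:\ECH(M,\xi,\Gamma)\ne0\}$, and let $x$ denote the Thurston norm on $H^1(M;\RR)$. We need three facts from $3$--manifold topology.

First, if $M$ is irreducible, monopole Floer homology detects the Thurston norm \cite[\S\S40--41]{KM}. By (E1), this means that
\begin{equation}\label{eq:norm}
\min_{\Gamma\in\sS}\ \big(\langle c_1(\xi),z\rangle+2z(\Gamma)\big)=-x(z)\qquad\text{for all }z\in H^1(M;\ZZ).
\end{equation}

Second, suppose $b_1(M)\ge2$. Then the Alexander polynomial $\Delta_M$ is the generating function of the Seiberg--Witten invariants \cite{MT}. For non-torsion spin$^c$ structures these are the Euler characteristics of the Floer groups \cite{KM}. The one-variable Alexander polynomial of a nonzero class $z$ is nonzero if and only if the specialization $\Delta_M(t^z)$ is nonzero \cite{Mc}. When $b_1(M)=1$, the one-variable polynomial is always nonzero.

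Third, if $z\neq0$ is an integral class that is not fibered, then there is a finite regular cover in which the pullback of $z$ has vanishing one-variable Alexander polynomial \cite{FV}.

\begin{prop}\label{prop:fiber}
If $\lambda$ has no null-homologous Reeb link, then $\xi$ is tight and $M$ fibers over the circle with a fiber $F$ of genus $g\ge2$ satisfying $|\langle c_1(\xi),[F]\rangle|=2g-2$.
\end{prop}

\begin{proof}
There is no contractible closed orbit. By \cite{Ho}, $\xi$ is tight and $\pi_2(M)=0$, so $M$ is irreducible.

By Lemma~\ref{lem:rankone} and (E3), we have $0\in\sS$ and $\Gamma_0\in\sS\setminus\{0\}$. Each element of the finite set $\sS\setminus\{0\}$ is represented by a Reeb link, so these elements satisfy no nontrivial nonnegative relation. Hence the open cone
$$
\mathcal C=\{z\in H^1(M;\RR): z(\Gamma)>0\text{ for all }\Gamma\in\sS\setminus\{0\}\}
$$
is nonempty. For every integral $z\in\mathcal C$, equation \eqref{eq:norm} gives
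\begin{equation}\label{eq:extremal}
x(z)=-\langle c_1(\xi),z\rangle=2z(\Gamma_0)>0 .
\end{equation}

Fix a primitive $z\in\mathcal C$, and let $q:\widetilde M\to M$ be a connected cover of finite degree $d$ with $b_1(\widetilde M)\geq2$. The form $q^*\lambda$ has no null-homologous Reeb link, so its embedded contact homology in class $0$ is $\ZZ/2$. Let $\widetilde\Gamma\ne0$ be any other class in which this homology is nonzero. For every integral $z'\in\mathcal C$ we have
$$
x(q^*z')\le d\,x(z')=-\langle c_1(q^*\xi),q^*z'\rangle .
$$
Equation \eqref{eq:norm} for $\widetilde M$ therefore gives $z'(q_*\widetilde\Gamma)\ge0$. The class $q_*\widetilde\Gamma$ is represented by a Reeb link, so it is not torsion. Since $\mathcal C$ is open, it follows that $z(q_*\widetilde\Gamma)>0$.

Thus the spin$^c$ structure of $q^*\xi$ is the only one that contributes to its coefficient in $\Delta_{\widetilde M}(t^{q^*z})$, and that coefficient is odd. So the Alexander polynomial of $z$ is nonzero in every finite cover, and $z$ is fibered. The assertions about the fiber follow from \eqref{eq:extremal}.
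\end{proof}

\section{Global sections}\label{sec:section}

Let $\nu$ be a finite invariant measure on $M$, let $L$ be a possibly empty link of closed orbits, and let $y\in H^1(M\setminus L;\RR)$. Choose a closed $1$--form $\eta$ on $M_L$ representing $y$ and an invariant lift $\hat\nu$ of $\nu$ to $M_L$. Set
$$
\langle y,\nu\rangle=\int_{M_L}\eta(X)\,d\hat\nu .
$$
The flow on a boundary torus has a unique rotation number, so the result does not depend on the lift. Limits of invariant lifts are invariant lifts, so the pairing is continuous in $\nu$. It is unchanged when $L$ is enlarged. Write $\delta_\beta$ for the invariant measure on a closed orbit $\beta$ whose mass is the period. If $\beta$ is simple, then $\langle y,\delta_\beta\rangle=y(\lon+\theta\mer)$ in the notation of \eqref{eq:winding}.

\begin{defn}
An invariant probability measure $\nu$ is \emph{unlinked} if $\langle y,\nu\rangle=0$ for all $L$ and all $y$.
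\end{defn}

The next lemma is a form of Schwartzman's criterion; cf.\ \cite{Fr,Hr}.

\begin{lemma}\label{lem:schwartzman}
If there is no unlinked measure, then the flow has a global section.
\end{lemma}

\begin{proof}
The invariant probability measures form a compact convex set. By compactness, finitely many of the functions $\langle y_i,\cdot\rangle$ have no common zero on this set, and we may take a common link $L$ for them. By convexity, some linear combination $y$ of the $y_i$ is positive on the whole set.

If $\eta$ represents $y$, then the average of $(\varphi^t)^*\eta$ over a sufficiently long time interval is positive on $X$ throughout $M_L$. Perturb this closed form into a rational class and rescale it to a primitive integral class. Integrating it gives the required fibration.
\end{proof}

Fix $T$ as in (C1). Let $\oO$ be the space of closed orbits of period at most $T$, including multiple covers, and let $P\subset M$ be their union. Both are compact. The homology class is locally constant on $\oO$, so it takes only finitely many values there.

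\begin{prop}\label{prop:unlinked}
Every unlinked measure is supported in $P$.
\end{prop}

\begin{proof}
Let $\nu$ be an invariant probability measure whose support contains a point $p\notin P$. Write $\nu=\nu'+\nu''$, where $\nu'$ and $\nu''$ are the restrictions to $M\setminus P$ and $P$. We will find a class that is positive on $\nu$. Subsequences are taken freely.

\smallskip\noindent
\emph{Step 1: The classes.}
Fix a dense sequence $\beta_1,\beta_2,\ldots$ in $\oO$. Choose nondegenerate forms $\lambda_n$ defining $\xi$ and converging smoothly to $\lambda$, such that the simple orbit underlying each $\beta_i$ is a limit of simple closed orbits of $\lambda_n$. To arrange this, first make the first $n$ of these orbits nondegenerate by a small perturbation that keeps them closed. Then perturb generically, by so little that they persist.

Choose generic $J_n\to J$ and $p_n\to p$, and let $C_n$ be a curve through $(0,p_n)$ given by (C1). Write $L_n=L_{C_n}$ and $y_n=y_{C_n}$. We may assume that the number of ends and their multiplicities are constant, and that the asymptotic orbits converge. The limits form a link $L\subset P$.

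Restricting $y_n$ to the complement of a tubular neighborhood of $L$ gives a class $\bar y_n\in H^1(M\setminus L;\ZZ)$. For each loop $c$ in $M\setminus L$, we have $\bar y_n(c)=y_n(c)$ when $n$ is large. The values of $\bar y_n$ on the meridians of $L$ do not depend on $n$, so
\begin{equation}\label{eq:difference}
\bar y_n-\bar y_1\in H^1(M;\ZZ).
\end{equation}

\smallskip\noindent
\emph{Step 2: Control away from $P$.}
Suppose a limit curve as in (C2) contains an open piece of the surface $\RR\times\varphi^\RR(x)$. By unique continuation it contains the whole surface. Since its slices have length at most $T$, it follows that $x\in P$. Thus over $M\setminus P$, limit curves meet these surfaces only in isolated points, and they have positive $d\lambda$--energy near each of their points.

Let $K\subset M\setminus P$ be compact. By (C2) and the preceding remark, there is $\epsilon>0$ with the following property for large $n$: whenever $C_n$ meets $[j,j+1]\times K$, it has energy at least $\epsilon$ in $[j-1,j+2]\times M$. The total energy is at most $T$, so the number of such integers $j$ is bounded independently of $n$. This has two consequences.

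(a) The area of $C_n\cap(\RR\times K)$ is bounded. Integrating a Thom form shows that $y_n(c)$ is bounded for each loop $c$ in $M\setminus P$. The classes of such loops span a finite-dimensional subspace of $H_1(M;\RR)$. By \eqref{eq:difference}, we may therefore assume that all the $\bar y_n$ agree on loops in $M\setminus P$.

(b) Let $Z\subset M\setminus P$ be the set of accumulation points of the sets $\pi(C_n)$ as $n\to\infty$. After passing to a diagonal subsequence, $Z$ is locally contained in the projections of finitely many compact pieces of limit curves. Hence $Z$ meets each compact orbit arc in $M\setminus P$ in a finite set.

\smallskip\noindent
\emph{Step 3: The measure $\nu'$.}
We may assume that the untranslated curves $C_n$ converge. The limit meets $\RR\times\varphi^\RR(p)$ at $(0,p)$ in an isolated, hence positive, intersection. This intersection persists under perturbation. So there are a small transverse open disk $\Delta$ through $p$ and a number $\delta>0$ such that $\varphi^{[-\delta,\delta]}(\Delta)$ is an embedded flow box and, for large $n$, every $\lambda_n$--trajectory crossing $\Delta$ meets $\pi(C_n)$ within time $\delta/2$.

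Let $x\in M\setminus P$ be recurrent. By (b), after moving $x$ along its orbit we can find an open ball $D\subset M\setminus P$ around $x$ that misses $\pi(C_n)$ for all large $n$. Choose $t_i\to\infty$ with $\varphi^{t_i}(x)\in D$, and close the arc $\varphi^{[0,t_i]}(x)$ inside $D$ to a loop $c_i$.

Fix $i$ and take $n$ large. Then $c_i$ is homotopic in $M\setminus(P\cup L_n)$ to a loop consisting of a nearby $\lambda_n$--trajectory and an arc in $D$. All intersections of this loop with $\pi(C_n)$ are positive. By (a),
$$
\bar y_1(c_i)=y_n(c_i)\ \ge\ \#\{t\in[0,t_i]:\varphi^t(x)\in\Delta\}-2 .
$$
Divide by $t_i$, let $i\to\infty$, and integrate over $x$ using the ergodic theorem. This shows that $\langle\bar y_1,\nu'\rangle$ is at least the flux of $\nu'$ through $\Delta$, which is positive because $p\in\operatorname{supp}\nu$. The same loops compute $\langle\bar y_n,\nu'\rangle$, so
\begin{equation}\label{eq:positive}
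\langle\bar y_n,\nu'\rangle=\langle\bar y_1,\nu'\rangle>0\qquad\text{for all }n .
\end{equation}

\smallskip\noindent
\emph{Step 4: The measure $\nu''$.}
We first claim that
\begin{equation}\label{eq:atoms}
\liminf_{n\to\infty}\ \langle\bar y_n,\delta_{\beta_i}\rangle\ge0\qquad\text{for each }i .
\end{equation}
We may assume that $\beta=\beta_i$ is simple. After conjugating by diffeomorphisms that converge smoothly to the identity, we may also assume that $\beta$ is an orbit of each $\lambda_n$. Its rotation numbers $\theta_n$ converge to its rotation number $\theta$ for $\lambda$.

Let $\lon,\mer$ be a longitude and meridian on a fixed tube around $\beta$ that misses $L\setminus\beta$. Let $\lon_n,\mer_n$ be the corresponding curves on a tube so thin that it misses $L_n\setminus\beta$. Each component $\beta'\ne\beta$ of $L_n$ in the fixed tube is a closed braid, with $j'$ strands and winding number $w'$ about $\beta$, say. Comparing the two tubes gives
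\begin{align*}
\langle\bar y_n,\delta_\beta\rangle=y_n(\lon+\theta\mer)
&=y_n(\lon_n+\theta_n\mer_n)+(\theta-\theta_n)\,y_n(\mer_n)\\
&\qquad+\sum_{\beta'}(j'\theta-w')\,y_n(\mer_{\beta'}),
\end{align*}
where $\mer_{\beta'}$ is the meridian of $\beta'$. The first term on the right is nonnegative by \eqref{eq:winding}. The values of $y_n$ on meridians are bounded, as are the numbers $j'$ and the number of summands. Finally $j'\theta-w'\to0$, because the vector fields converge on the blow-up $M_\beta$ and the orbits $\beta'$ approach its boundary torus. This proves \eqref{eq:atoms}.

Now $\nu''$ is an integral of the measures $\delta_\beta$ over $\beta\in\oO$. The homology class is locally constant on $\oO$, and $\langle\bar y_1,\delta_\beta\rangle$ is continuous in $\beta$. So for any $\epsilon>0$ there is a finite nonnegative combination $\nu_\epsilon$ of the $\delta_{\beta_i}$ which has the same class in $H_1(M;\RR)$ as $\nu''$ and satisfies $|\langle\bar y_1,\nu''-\nu_\epsilon\rangle|<\epsilon$. By \eqref{eq:difference}, this inequality holds with any $\bar y_n$ in place of $\bar y_1$. Hence $\liminf_n\langle\bar y_n,\nu''\rangle\ge0$.

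Together with \eqref{eq:positive}, this gives $\langle\bar y_n,\nu\rangle>0$ for large $n$. So $\nu$ is not unlinked.
\end{proof}

\begin{cor}\label{cor:section}
If $\lambda$ has no null-homologous Reeb link, then its flow has a global section.
\end{cor}

\begin{proof}
An unlinked measure has class zero in $H_1(M;\RR)$, as one sees by taking $L=\emptyset$. By Proposition~\ref{prop:unlinked}, this class is a nontrivial nonnegative combination of the finitely many classes of orbits in $\oO$. That would give a null-homologous Reeb link. So there is no unlinked measure, and Lemma~\ref{lem:schwartzman} applies.
\end{proof}

\section{Horseshoes}\label{sec:horseshoe}

In this section we assume that the flow has a global section $S$, with return map $f:S\to S$, and that $z\in H^1(M;\RR)$ is nonnegative on every closed orbit. By a \emph{horseshoe} we mean a transitive, locally maximal hyperbolic Cantor set of $f$ in the interior of $S$.

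Call a periodic point of a horseshoe \emph{two-sided} if the horseshoe accumulates on it from both sides in both its stable and its unstable manifold. All but finitely many periodic points are two-sided (see \cite[Appendix~2]{PT}).

Given a rectangle $Q\cong[-2,2]^2$ in $S$ with coordinates $(u,v)$, and signs $a,b\in\{\pm1\}$, write
$$
Q_0=[-1,1]^2,\qquad V_a=\{1\le au\le2\},\qquad H_b=\{1\le bv\le2\}.
$$
A path \emph{crosses} one of these rectangles if it lies in the rectangle and joins its left and right sides.

\begin{lemma}\label{lem:frame}
Every two-sided periodic point lies in the interior of $Q_0$ for some smooth rectangle $Q$ in the interior of $S$ with the following properties.
\begin{enumerate}
\item[(i)] There is $n_0$ such that, for all $n\ge n_0$, the sets $f^n(\{|u|=2\})$ and $f^{-n}(\{|v|=2\})$ are disjoint from $Q$.
\item[(ii)] For all $a,b$ there is $j_{ab}\geq1$ such that every path crossing $V_a$ has a subpath whose image under $f^{j_{ab}}$ crosses $H_b$.
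\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be another periodic orbit in the horseshoe. Its stable and unstable manifolds are dense in the stable and unstable laminations. Since the given point is two-sided, we can choose a small rectangle $Q$ around it, disjoint from $O$, such that the segments $\{u=\pm\frac32\}$ and $\{u=\pm2\}$ lie in $W^s(O)$, while $\{v=\pm\frac32\}$ and $\{v=\pm2\}$ lie in $W^u(O)$. Property (i) holds because these segments converge to $O$ under forward and backward iteration respectively.

For (ii), let $I$ be a compact arc of $W^u(O)$ containing $\{v=\frac32b\}$ in its interior. By the inclination lemma, for a suitable large $j$ the map $f^j$ sends a thin vertical strip around $\{u=\frac32a\}$ onto a thin strip along $I$, with the two vertical sides going near the two ends of $I$. Any path crossing $V_a$ has a subpath crossing the first strip. The image of that subpath runs the length of the second strip, and so it has a subpath crossing $H_b$.
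\end{proof}

Fix such a rectangle $Q$. Choose a closed $1$--form $\eta$ on $M$ which represents $z$ and vanishes near $Q$. For $x\in S$, let $D_n(x)$ be the integral of $\eta$ along the trajectory from $x$ to $f^n(x)$. By Stokes' theorem, $D_n$ is constant along any path in $Q\cap f^{-n}(Q)$. By our hypothesis on $z$, we have $D_n(x)\ge0$ whenever $x\in Q$ and $f^n(x)=x$. The next proposition extends this inequality, up to a constant, to trajectories that need not close up.

\begin{prop}\label{prop:backtrack}
There is a constant $C$ such that $D_n(x)\ge-C$ whenever $n\geq0$ and both $x$ and $f^n(x)$ lie in $Q_0$.
\end{prop}

\begin{proof}
We may assume $n\ge n_0$. Consider the compact set
$$
K=\{x'\in Q\cap f^{-n}(Q):D_n(x')=D_n(x)\}.
$$

Let $\ell$ be the vertical segment in $Q$ through $f^n(x)$. By (i), the arc $f^{-n}(\ell)$ has its endpoints outside $Q$ and misses the vertical sides of $Q$. Following it from $x$ until it first reaches $\partial Q$, we obtain an arc $\tau\subset K$ from $x$ to a side $\{v=2b\}$, with $f^n(\tau)\subset\ell$. This fixes the sign $b$.

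Now let $\sigma$ be any path crossing $H_b$. It meets $\tau$, at a point whose image under $f^n$ has $|u|\le1$. By (i), the path $f^n(\sigma)$ has its endpoints outside $Q$ and misses the horizontal sides of $Q$. Following $\sigma$ from the meeting point until its image first reaches $\partial Q$, we find a subpath of $\sigma$ in $K$ whose image under $f^n$ crosses $V_a$ for some $a$. By (ii), a further subpath has image under $f^{n+j_{ab}}$ crossing $H_b$.

Define disjoint compact sets
$$
K_a=\{x'\in K\cap H_b: f^n(x')\in V_a,\ f^{n+j_{ab}}(x')\in H_b\},\qquad a=\pm1,
$$
and let $\psi:K_{1}\cup K_{-1}\to H_b$ equal $f^{n+j_{ab}}$ on $K_a$. We have shown that every path crossing $H_b$ has a subpath in the domain of $\psi$ whose image crosses $H_b$.

It follows that $\psi$ has a fixed point, by the following argument from \cite{PZ}. By the intermediate value theorem, the compact set $\{u\circ\psi=u\}$ meets every path crossing $H_b$. It therefore contains a connected set joining the top and bottom of $H_b$. Since $\psi$ takes values in $H_b$, the function $v\circ\psi-v$ vanishes somewhere on this connected set.

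If $x'\in K_a$ is the fixed point, then
$$
0\le D_{n+j_{ab}}(x')=D_n(x)+D_{j_{ab}}(f^n(x')).
$$
The last term is bounded independently of $x$ and $n$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

The results of \S1 will follow from a statement that holds on any $3$--manifold. Suppose $S$ is a global section over $L$. Then $L\neq\emptyset$ by Stokes' theorem, and $M_L$ is the mapping torus of $f$. The Nielsen--Thurston decomposition of $f$ cuts $M_L$ along tori into Seifert fibered pieces and mapping tori of pseudo-Anosov maps. We call the latter the \emph{pseudo-Anosov pieces}.

\begin{thm}\label{thm:technical}
Suppose the flow has a global section and $z\in H^1(M;\RR)$ is nonnegative on every closed orbit. Then:
\begin{enumerate}
\item $z$ vanishes on every periodic orbit of every horseshoe;
\item $z$ vanishes on $H_1(N;\RR)$ for every pseudo-Anosov piece $N$.
\end{enumerate}
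\end{thm}

\begin{proof}[Proof of (1)]
Suppose $z$ is positive on some periodic orbit of a horseshoe. Then it is positive on infinitely many, namely on those that shadow this orbit for most of their length. So there is a two-sided periodic point $p$, of period $q$ say, whose closed orbit $\gamma$ has $z(\gamma)>0$. Apply \S\ref{sec:horseshoe} to $p$. With $C$ as in Proposition~\ref{prop:backtrack}, choose an integer $r\geq1$ such that
$$
2r\,z(\gamma)-C>\max\{z(\Gamma_0),0\}.
$$

Take a non-periodic point very close to $p$, for instance on its stable manifold, and a small closed disk $B\subset Q_0$ around that point. We can arrange the following:
\begin{itemize}
\item $f^{rq}(B)$ and $f^{-rq}(B)$ lie in $Q_0$;
\item $D_{rq}=r\,z(\gamma)$ on $B$ and on $f^{-rq}(B)$;
\item $f^i(B)\cap B=\emptyset$ for $1\le i\le2rq$.
\end{itemize}
If $x$ and $f^n(x)$ lie in $B$ with $n\ge1$, then $n>2rq$. Proposition~\ref{prop:backtrack} then gives
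\begin{equation}\label{eq:large}
D_n(x)=2r\,z(\gamma)+D_{n-2rq}(f^{rq}(x))>\max\{z(\Gamma_0),0\}.
\end{equation}

Let $W=\varphi^{[-\epsilon,\epsilon]}(B)$ be a flow box so thin that $\eta$ vanishes on it. Choose a nonzero smooth function $\rho\ge0$ supported in the interior of $W$, and put $\lambda_t=e^{t\rho}\lambda$ for $t\in[0,t_0]$. If $t_0$ is small, the Reeb field of $\lambda_t$ is transverse to the disks $\varphi^s(B)$, $|s|\le\epsilon$. A closed orbit of $\lambda_t$ that meets the support of $\rho$ therefore consists of arcs inside $W$, alternating with trajectories of $X$ from the top of $W$ to its bottom. By \eqref{eq:large}, the value of $z$ on such an orbit exceeds $z(\Gamma_0)$. Every other closed orbit of $\lambda_t$ is an orbit of $\lambda$, and $z$ is nonnegative on it.

Consequently no orbit set of $\lambda_t$ in class $\Gamma_0$ meets the support of $\rho$. By (E2), the continuous function $t\mapsto c_{\sigma_k}(\lambda_t)$ takes values in the set of actions of $\lambda$. That set has measure zero, so the function is constant for every $k$. This contradicts (E3), because $\lambda_{t_0}$ has larger volume than $\lambda$.
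\end{proof}

For the second part we use two theorems from surface dynamics. Let $\Phi$ be the Nielsen--Thurston representative of the isotopy class of $f$. The isotopy identifies the mapping torus of $\Phi$ with $M_L$.

\begin{enumerate}
\item[(D1)] \emph{Global shadowing} (Handel \cite{Ha}; Boyland \cite{Bo} for reducible classes). Let $\Sigma$ be a compact $\Phi$--invariant set of regular interior points of a pseudo-Anosov component. There is a compact $f$--invariant set and a continuous map from it onto $\Sigma$ which semiconjugates $f$ to $\Phi$. Corresponding trajectories of the two suspension flows have lifts to the universal cover that stay a uniformly bounded distance apart.
\item[(D2)] \emph{Approximation by horseshoes} (Katok; see \cite{KaM}). An ergodic measure of positive entropy for a smooth diffeomorphism of a closed surface is a weak limit of invariant measures carried by horseshoes.
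\end{enumerate}

\begin{proof}[Proof of (2)]
Suppose $z$ is nonzero on $H_1(N;\RR)$. The regular interior closed orbits of the suspension flow of $\Phi$ in $N$ span this space \cite{Fr}, so $z$ is nonzero on one of them. This orbit lies in a horseshoe $\Sigma$ of $\Phi$ consisting of regular interior points. On $\Sigma$ we choose an ergodic measure of positive entropy so close to the periodic measure that the average of $z$ over it is nonzero.

By (D1), this measure is a factor of an ergodic $f$--invariant measure $\mu$. Entropy does not increase under factors, so $\mu$ has positive entropy, and in particular it gives no mass to $\partial S$. Since corresponding trajectories stay a bounded distance apart, the average of $z$ over $\mu$ is the same nonzero number.

Extend an iterate of $f$ to a closed surface containing $S$, and apply (D2). Periodic measures are dense among the invariant measures on a horseshoe. We therefore find homoclinically related hyperbolic periodic orbits in the invariant open set $\operatorname{int}S$ on which $z$ is nonzero. These lie in a horseshoe in $\operatorname{int}S$, contradicting (1).
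\end{proof}

It remains to find a pseudo-Anosov piece that carries the homology of $M$.

\begin{lemma}\label{lem:degree}
If $M$ is hyperbolic and the flow has a global section, then there is a pseudo-Anosov piece $N$ for which $H_1(N;\RR)\to H_1(M;\RR)$ is surjective.
\end{lemma}

\begin{proof}
The pieces of $M_L$, together with solid tori around the components of $L$, decompose $M$ along tori into manifolds $N_1,\ldots,N_k$. Each $N_i$ is Seifert fibered or is a pseudo-Anosov piece.

Since $M$ is closed and hyperbolic, the fundamental group of each torus has trivial or infinite cyclic image in $\pi_1(M)$. Some essential simple closed curve on the torus is therefore null-homotopic in $M$. As $\pi_2(M)=0$, the inclusion of the torus extends to a map of a solid torus having this curve as its meridian.

Attach this solid torus to the pieces on both sides. We obtain closed oriented Dehn fillings $\widehat N_i$ of the $N_i$, and maps $\widehat N_i\to M$. The solid tori cancel in pairs, so the degrees of these maps add up to $1$. Choose $i$ for which the degree is nonzero.

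Then $\widehat N_i$ has positive simplicial volume. Dehn fillings of Seifert manifolds have simplicial volume zero, so $N_i$ is a pseudo-Anosov piece. A map of nonzero degree is surjective on real homology, and so is the map $H_1(N_i;\RR)\to H_1(\widehat N_i;\RR)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
Suppose the convex cone generated by the classes of closed orbits is not all of $H_1(M;\RR)$. Then it lies in a closed half-space, so some $z\ne0$ is nonnegative on every closed orbit. By Theorem~\ref{thm:technical} and Lemma~\ref{lem:degree}, $z=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exception}]
Suppose $\lambda$ has no null-homologous Reeb link. Proposition~\ref{prop:fiber} shows that $M$ fibers over the circle, and gives all of Theorem~\ref{thm:exception} except its last sentence. By Corollary~\ref{cor:section}, the flow has a global section.

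Assume that $M$ is hyperbolic, and let $\gamma$ be any closed orbit. By Theorem~\ref{thm:span}, the class $-[\gamma]$ is a nonnegative combination of classes of closed orbits. This is a nontrivial nonnegative relation, and it produces a null-homologous Reeb link, a contradiction.

Hence $M$ is not hyperbolic, which proves Theorem~\ref{thm:main}. By Thurston's hyperbolization theorem for surface bundles, the monodromy is not pseudo-Anosov. This completes the proof of Theorem~\ref{thm:exception}.
\end{proof}

\end{document}
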